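\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{rmk}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathbb W}
\newcommand{\1}{\mathbf 1}
\newcommand{\Var}{\mathrm{Var}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\textbf{\Large The Koml\'os--Major--Tusn\'ady approximation for weakly dependent sequences: the optimal logarithmic rate}
\vskip15pt
\textbf{Abstract}
\end{center}

We prove a Koml\'os--Major--Tusn\'ady theorem under mixing assumptions alone. Suppose that a stationary sequence has strong mixing, or $\tau$-mixing, coefficients of order $\exp(-ck^{\gamma_1})$ and tails of order $\exp(-ct^{\gamma_2})$, where $1/\gamma:=1/\gamma_1+1/\gamma_2>1$. Then its partial sums stay within $O((\log n)^{1/\gamma})$ of a Brownian motion. This rate is optimal for every such pair $(\gamma_1,\gamma_2)$. For bounded geometrically mixing sequences the error is $O((\log n)^{1+\varepsilon})$. The results apply to Markov chains, to functions of linear processes and to ARCH models.

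\section{Introduction}

Let $(X_i)$ be a stationary sequence of centered real random variables, with partial sums $S_n$. We ask how closely the trajectory of $(S_n)$ can be followed by a Brownian motion when the sequence is only known to be mixing, at an exponential or semiexponential rate.

For independent variables with variance $\sigma^2$, the answer is due to Koml\'os, Major and Tusn\'ady (1975, 1976). If $X_0$ has an exponential moment, there is a Brownian motion $W$ such that $S_n-\sigma W_n=O(\log n)$ almost surely. By B\'artfai (1966), $O$ cannot be replaced by $o$ unless $X_0$ is Gaussian.

Suppose now that, for some $\gamma_1>0$ and $\gamma_2\in\,]0,\infty]$, the strong mixing coefficients and the tails satisfy
\begin{equation}\label{H}
\alpha(k)\le a\exp(-ck^{\gamma_1}),\qquad \PP(|X_0|>t)\le a\exp(-ct^{\gamma_2}),
\end{equation}
and define $\gamma$ by $1/\gamma=1/\gamma_1+1/\gamma_2$. When $\gamma<1$, Theorem 1 and Remark 3 of Merlev\`ede, Peligrad and Rio (2011) give a constant $C_0$, depending only on $a,c,\gamma_1,\gamma_2$, such that
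\begin{equation}\label{MPR}
\PP\Bigl(\max_{k\le n}|S_k|\ge x\Bigr)\le C_0n\exp(-x^\gamma/C_0)+C_0\exp(-x^2/(C_0n))
\end{equation}
for all $n\ge1$ and $x>0$. Their result needs no stationarity and also covers $\tau$-mixing sequences. They deduced the moderate deviations principle for the speeds $a_n$ with $a_nn^{\gamma/(2-\gamma)}\to\infty$. Both results suggest that, outside an event of probability $e^{-x}$, the sums are Gaussian up to an error $(x+\log n)^{1/\gamma}$. The strongest form of this statement is a coupling of trajectories.

The known couplings are far from it. Under mixing conditions the subject goes back to Philipp and Stout (1975). Merlev\`ede and Rio (2012) reached the rate $n^{1/3}$ up to logarithms. Dedecker, Merlev\`ede and Rio (2023) reached $n^{1/4}$ up to logarithms for bounded variables, and this is also the limit of the Skorokhod embedding. The better rates that we know of rely on an underlying independent structure. Berkes, Liu and Wu (2014) obtained $o(n^{1/p})$ for functions of iid innovations. Related methods give powers of $\log n$ for some dynamical systems (Cuny, Dedecker, Korepanov and Merlev\`ede, 2020), and for functions of innovations with semiexponential tails and coupling coefficients (Cuny, Dedecker and Merlev\`ede, 2023). Merlev\`ede and Rio (2015) obtained $O(\log n)$ for geometrically ergodic Markov chains with a one-step minorization, by regeneration. A general mixing sequence has neither innovations nor regeneration times.

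We prove that, under (\ref{H}) or its $\tau$-mixing version, with $\gamma<1$ and positive asymptotic variance $\sigma^2$,
\begin{equation}\label{main}
S_n-\sigma W_n=O\bigl((\log n)^{1/\gamma}\bigr)\quad\text{almost surely},
\end{equation}
and that this order cannot be improved.

The proof is a Lindeberg replacement on trajectories, performed from right to left. Each block is absorbed into the Brownian motion that follows it, in such a way that the displacement is small far from the block. Conditioning a block on a later position of the path amounts to an exponential change of measure. The main task is therefore to couple exponentially tilted blocks. We do this by induction over finitely many scales, using a sharp estimate of Laplace transforms and Gaussian isoperimetry.

Several tools are borrowed. Inequality (\ref{MPR}) is our starting point, and the martingale corrector is that of Gordin (1969). The drift used far from a block is that of F\"ollmer (1985), which Eldan, Mikulincer and Zhai (2020) applied to the central limit theorem. The random placement of gaps resembles the shifting method of Hochbaum and Maass (1985). As in Koml\'os, Major and Tusn\'ady, the last step bounds a sum of squared Gaussian variables over all scales.

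\section{Main results}

Let $(X_i)_{i\in\mathbb Z}$ be strictly stationary and centered, and let $\M_k=\sigma(X_i,\,i\le k)$. The probability space is assumed to carry a uniform variable independent of the sequence. Following Dedecker and Prieur (2004), for an integrable real variable $Y$ put
\[
\tau(\M,Y)=\Bigl\|\sup_f\bigl|\E(f(Y)\,|\,\M)-\E f(Y)\bigr|\Bigr\|_1,
\]
where $f$ ranges over the $1$-Lipschitz functions. Let $\tau(k)$ be the supremum of $m^{-1}\tau(\M_0,f(X_{j_1},\dots,X_{j_m}))$ over $m\ge1$, over $k\le j_1<\dots<j_m$, and over the functions $f$ that are $1$-Lipschitz for the $\ell^1$ norm. We assume that, for some positive $a$ and $c$,
\begin{gather}
\tau(k)\le a\exp(-ck^{\gamma_1})\quad(k\ge1),\label{h1}\\
\PP(|X_0|>t)\le a\exp(-ct^{\gamma_2})\quad(t>0),\label{h2}\\
\gamma<1,\quad\text{where }1/\gamma=1/\gamma_1+1/\gamma_2.\label{h3}
\end{gather}
For $\gamma_2=\infty$, (\ref{h2}) means that $X_0$ is bounded. After rescaling, these are the hypotheses under which (\ref{MPR}) is proved. The series $\sigma^2=\sum_{k\in\mathbb Z}\E(X_0X_k)$ converges absolutely.

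\begin{thm}\label{T1}
Assume (\ref{h1}), (\ref{h2}), (\ref{h3}) and $\sigma>0$. For every $A>0$ there is a constant $C$ with the following property. For every $n\ge2$ there is a standard Brownian motion $W$, independent of $\M_0$, such that
\[
\PP\Bigl(\max_{k\le n}|S_k-\sigma W_k|>C(\log n)^{1/\gamma}\Bigr)\le n^{-A}.
\]
\end{thm}

\begin{cor}\label{C1}
Under the same assumptions, there is a standard Brownian motion for which (\ref{main}) holds.
\end{cor}

\begin{rmk}
By Lemma 7 in Dedecker and Prieur (2004), (\ref{H}) implies (\ref{h1}) with other constants. Strongly mixing sequences are therefore covered.
\end{rmk}

\begin{rmk}
Apply Theorem \ref{T1} with $A=1$ and $\lceil ne^x\rceil$ in place of $n$. For all $n\ge2$ and $x\ge0$ this gives a Brownian motion, depending on $n$ and $x$, such that
\[
\PP\Bigl(\max_{k\le n}|S_k-\sigma W_k|>C(x+\log n)^{1/\gamma}\Bigr)\le e^{-x}.
\]
In particular $\PP(\max_{k\le n}|S_k|\ge\sigma\sqrt{2nx}+C(x+\log n)^{1/\gamma})\le3e^{-x}$. Also, if $a_n\to0$ and $a_nn^{\gamma/(2-\gamma)}\to\infty$, the error is $o(\sqrt{n/a_n})$ for $x=O(1/a_n)$. So in the stationary case the moderate deviations principle of Merlev\`ede, Peligrad and Rio follows from Schilder's theorem, in functional form.
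\end{rmk}

\begin{thm}\label{T2}
For every pair $(\gamma_1,\gamma_2)$ satisfying (\ref{h3}), there is a stationary, centered, absolutely regular sequence satisfying (\ref{H}), with $\sigma>0$, such that for any Brownian motion $W$ on the same space
\[
\liminf_{n\to\infty}\,(\log n)^{-1/\gamma}\max_{k\le n}|S_k-\sigma W_k|>0\quad\text{almost surely}.
\]
\end{thm}

Since (\ref{h1}) remains true when $\gamma_1$ is decreased, Corollary \ref{C1} also has the following consequence.

\begin{cor}\label{C2}
Assume (\ref{h1}), (\ref{h2}), $\sigma>0$ and $\gamma\ge1$. For every $\varepsilon>0$ there is a Brownian motion such that $S_n-\sigma W_n=O((\log n)^{1+\varepsilon})$ almost surely.
\end{cor}

This covers bounded geometrically mixing sequences. The exponent $1$ cannot be lowered, by B\'artfai's theorem, but we do not determine the exact order of the error when $\gamma\ge1$.

\subsection{Applications}

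Conditions (\ref{h1}) and (\ref{h2}) are checked for the following classes in Merlev\`ede, Peligrad and Rio (2011). We assume $\sigma>0$ and $\gamma<1$.

\emph{Functions of absolutely regular processes.} Let $X_i=f(Y_i)$ be centered and satisfy (\ref{h2}), where $(Y_i)$ is stationary with $\beta(k)\le a\exp(-ck^{\gamma_1})$. Then (\ref{main}) holds. For Markov chains no atom or one-step minorization is needed. For instance, geometric mixing and $\E\exp(\delta|X_0|)<\infty$ give the rate $(\log n)^2$.

\emph{Functions of linear processes.} Let $X_i$ be a centered Lipschitz function of $\sum_{j\ge0}a_j\xi_{i-j}$, where the stationary innovations satisfy (\ref{h2}), and both $|a_k|$ and $\beta_\xi(k)$ are $O(\exp(-ck^{\gamma_1}))$. Then (\ref{main}) holds, although $(X_i)$ need not be strongly mixing.

\emph{ARCH($\infty$) models.} For the centered squares of the bounded ARCH($\infty$) processes with geometrically decreasing coefficients considered in that paper, $\gamma=1/2$. The rate is thus $(\log n)^2$.

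\section{Proofs}

\subsection{Some auxiliary results}

We take $\sigma=1$, write $S(J)=\sum_{i\in J}X_i$, and extend $S_t$ to real $t$ by linear interpolation. The integer $n$ is always large. Given a large constant $K$, set
\begin{gather*}
u=\log n,\qquad \Psi=(Ku)^{1/\gamma},\qquad \ell=\lceil\Psi^2/u\rceil,\qquad p=1\vee\gamma_1^{-1},\\
R=[u^{(1-\gamma)/20}],\qquad g=\lceil Ru^p\rceil,\qquad B=\lceil500/(\gamma(1-\gamma))\rceil .
\end{gather*}
Here $\Psi$ is the permitted error, $\ell$ is a length over which no coupling is needed, and $g$ is the length of the gaps. Since $p\le1/\gamma$ and $\gamma<1$,
\begin{equation}\label{room}
R^{20}u^{p+1}\le\Psi^2\qquad\text{and}\qquad R^{20}u\le\Psi .
\end{equation}
Let $N_0=\ell$ and $N_{i+1}=RN_i+(R-1)g$. Let $i_*$ be the first index with $N_i\ge\Psi^{24}$, and let $L=N_{i_*}+2g$. Then $\Psi^{24}\le L\le\Psi^{25}$, and $i_*$ is bounded by a constant depending only on $\gamma$.

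Call a set of integers \emph{simple} if it lies in $[1,3n]$, has diameter at most $2L$, and is a union of at most $R^2$ intervals. There are at most $n^2$ simple sets. Apply (\ref{MPR}) to the subsequence indexed by each of them. For large $K$, the event
\[
\mathcal E=\bigl\{|S(J)|\le\sqrt{Ku|J|}+\Psi\ \text{ for every simple }J\bigr\}
\]
satisfies $\PP(\mathcal E^c)\le n^{-K/(2C_0)}$. \emph{Until the last lines of Section \ref{S32}, $\PP$ and $\E$ refer to the conditional probability given $\mathcal E$.} The $\sigma$-fields $\M_k$ are unchanged.

\medskip\noindent\textit{Conventions.} The constants $C_0,C_1,C_2$ depend only on the law of the sequence. The statements below involve a range parameter $D\ge1$ and \emph{negligible} numbers, denoted by $\epsilon_n$. They are to be read as follows: for all $A$ and $D$, if $K$ is large enough, the statement holds with $\epsilon_n\le n^{-A}$, uniformly in the other parameters. The constants denoted by $C$, or implied by $O$, may depend on $A$, $D$ and $K$. A proof may use an earlier statement with larger values of $A$ and $D$, but these values never depend on $K$. A random variable is negligible if its $\mathbb L^1$ norm is. An event is \emph{almost certain} if its complement has negligible probability. To \emph{weight} a probability by a positive function means to multiply it by that function and normalize.

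\medskip
Under the original probability, (\ref{h1}), (\ref{h2}) and a truncation show that the joint cumulant of $X_{i_1},\dots,X_{i_j}$ is $O(\exp(-c_jk^{\gamma_1}))$, where $k$ is the largest spacing between consecutive indices. Hence there are constants $\sigma_0$, $\kappa$ and $c'>0$ such that, for intervals $J$,
\begin{equation}\label{cum}
\begin{gathered}
\Var\,S(J)=|J|+\sigma_0+O(e^{-c'|J|^{\gamma_1}}),\\
\mathrm{cum}_3\,S(J)=\kappa|J|+O(1),\qquad \mathrm{cum}_j\,S(J)=O(|J|).
\end{gathered}
\end{equation}
For simple $J$, conditioning on $\mathcal E$ changes each moment of $S(J)$ by at most $n^{-K/C_2}$.

A function $\phi=\theta\1_J+\lambda\1_G$, with $J$ and $G$ disjoint and simple, is \emph{admissible} if $\|\phi\|_\infty\le Du/\Psi$ and $\|\phi\|_2^2\le Du$. We put $X(\phi)=\sum_i\phi_iX_i$ and $F(\phi)=\log\E e^{X(\phi)}$. The function $F$ is convex.

\begin{lma}\label{L1}
Let $\phi$ be admissible.
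\begin{enumerate}
\item[(i)] We have $|X(\phi)|\le4D\sqrt Ku$ and $-\epsilon_n\le F(\phi)\le C_1\|\phi\|_2^2+\epsilon_n$. If $\phi=\theta\1_J$ and $\theta^2|J|\le1$, then $\E(|S(J)|^je^{|\theta S(J)|})\le C|J|^{j/2}$ for each fixed $j\ge2$.
\item[(ii)] Let $f$ be a function of at most $5L$ variables $X_i$ with $i>k+g$, whose supremum and Lipschitz norms are at most $n^{D\sqrt K}$. Then $\|\E(f\,|\,\M_k)-\E f\|_1\le n^{-K/C_2}$.
\item[(iii)] Let $1\le v\le Du$, $\|\phi\|_2^2\le6v$, and let $\phi'$, $\phi''$ be the restrictions of $\phi$ to the left and to the right of an interval of length at least $Rv^p$ on which $\phi$ vanishes. Then $|F(\phi)-F(\phi')-F(\phi'')|\le L^{-3}$.
\end{enumerate}
\end{lma}

\noindent\textbf{Proof.} The first bound follows from the definition of $\mathcal E$. Let $\theta\1_J$ be admissible. If $x\le\Psi$, then $|\theta|x\le Dx^\gamma/K$. If $\Psi\le x\le\sqrt{Ku|J|}+\Psi$, then $|\theta|x\le2D\sqrt Ku$ and $x^\gamma\ge Ku$. In both cases $|\theta|x\le x^\gamma/(2C_0)$ for large $K$. Integrating (\ref{MPR}), we get
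\[
\E\bigl(|S(J)|^je^{|\theta S(J)|}\bigr)\le b_j|J|^{j/2}\exp(b_j\theta^2|J|),
\]
where $b_j$ depends only on $j$, $\gamma$ and $C_0$. Since $\E S(J)$ is negligible, Taylor's formula and Jensen's inequality give (i) for $\theta\1_J$. The Cauchy--Schwarz inequality gives the general case.

If $f$ depends on at most $5L$ variables with $i>k+h$, then by duality
\begin{equation}\label{dec}
\|\E(f\,|\,\M_k)-\E f\|_1\le5L\,\mathrm{Lip}(f)\,\tau(h)+C\|f\|_\infty n^{-K/(2C_0)}.
\end{equation}
As $\tau(h)\le a\exp(-ch^{1/p})$, this proves (ii). For (iii), truncate $X(\phi')$ and $X(\phi'')$ from above at $z=b v+(\log u)^2$, where $b$ is a large multiple of $C_1$. By (i) and the Cauchy--Schwarz and Markov inequalities, this changes the three Laplace transforms, and the product of the last two, by $o(L^{-3})$. By (\ref{dec}), the covariance of the truncated exponentials is at most $Ce^{2z}(L\exp(-cR^{1/p}v)+n^{-K/(2C_0)})=o(L^{-3})$. The transforms are at least $1/2$, so (iii) follows. $\diamond$

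\medskip
After a truncation which has no effect on $\mathcal E$, (ii) applies to $e^{X(\phi)}$ and to powers of $S(J)$. Its bound stays negligible when multiplied by $n^{D\sqrt K}$. Note also that a negligible variable with values in $[0,1]$ stays negligible after weighting by $e^{X(\phi)}$. This follows from the Cauchy--Schwarz inequality, because $C_1$ does not depend on $K$.

The next proposition is the basic estimate of Laplace transforms. Put $\Lambda(\theta)=\theta^2/2+\kappa\theta^3/6$. For the values of $\theta$ that occur, $0\le\Lambda(\theta)\le\theta^2$.

\begin{prop}\label{P1}
Let $I$ be a simple interval of length $N\ge\ell$, and let $\theta^2N\le Du$. Then
\begin{equation}\label{press}
|F(\theta\1_I)-N\Lambda(\theta)|\le\frac{\Psi^2}{R^{10}N}.
\end{equation}
If $G\subset I$ is a union of at most $2R$ intervals of length at most $2g$, and $|\lambda|\le Du/\Psi$, then
\begin{equation}\label{gaps}
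F(\theta\1_{I\setminus G}+\lambda\1_G)-F(\theta\1_{I\setminus G})\le\frac{\Psi^2}{N}+\ell\lambda^2 .
\end{equation}
\end{prop}

\noindent\textbf{Proof.} Put $\theta_0^2=Du/N$, so that $\theta_0^2\ge1/L$. Below, $1\le v\le1+Du$ and $h(v)=\lceil Rv^p\rceil$.

\smallskip\textit{Step 1. Short intervals.} If $J$ is an interval with $|J|\theta_0^2\le1/R$, then
\begin{equation}\label{short}
F(\theta\1_J)=|J|\Lambda(\theta)+O(\theta_0^2).
\end{equation}
Indeed, by Lemma \ref{L1}(i), $F(\theta\1_J)$ equals its cumulant expansion to order $j-1$ up to $O(R^{-j/2})$. Choose $j$, independent of $n$, with $R^{-j/2}\le1/L$. Then use (\ref{cum}) and $|J|\theta^4\le\theta_0^2$.

\smallskip\textit{Step 2. Cutting an interval.} Let $\phi$ be admissible and supported by an interval $J$, with $\|\phi\|_2^2\le6v$, and put $h=h(v)$. We claim that $J$ contains at most $R+2$ intervals $J_k$, of length at most $|J|/R$ and separated by gaps of length $h$, such that
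\begin{equation}\label{cut}
F(\phi)\le\sum_kF(\phi\1_{J_k})+C\,\frac{Rh}{|J|}\,\|\phi\|_2^2+L^{-2}.
\end{equation}
Let $q=\lceil|J|/R\rceil$. If $q\le h$, take no interval and apply Lemma \ref{L1}(i). Otherwise let $H_s$ be the set of integers congruent modulo $q$ to one of $s+1,\dots,s+h$. By convexity, $F(\phi)-F(\phi\1_{H_s^c})\le\langle\nabla F(\phi),\phi\1_{H_s}\rangle$. The average of the right-hand side over $s=1,\dots,q$ is
\[
\frac hq\langle\nabla F(\phi),\phi\rangle\le\frac hq\bigl(F(2\phi)-F(\phi)\bigr)\le\frac hq\bigl(4C_1\|\phi\|_2^2+2\epsilon_n\bigr).
\]
Choose $s$ no worse than average, let the $J_k$ be the components of $J\setminus H_s$, and apply Lemma \ref{L1}(iii). This proves (\ref{cut}).

Each iteration below has a bounded number of generations, because lengths are divided by $R$ at each one. The terms $L^{-2}$ add up to at most $\theta_0^2$, and we omit them.

\smallskip\textit{Step 3. Upper bounds.} Let $J$ be an interval with $1+|J|\theta_0^2\le v$. Cut $J$ repeatedly, using the gap $h(1+vR^{-j})$ in generation $j$, and stop as soon as $R^j\ge Rv$. Generation $j$ has $O(R^j)$ pieces, so cutting it costs at most
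\[
CR^{j+2}(1+vR^{-j})^p\theta_0^2\le CR^3v^p\theta_0^2,
\]
since $p\ge1$. The $O(R^2v)$ final pieces satisfy (\ref{short}). Hence
\begin{equation}\label{up1}
F(\theta\1_J)\le|J|\Lambda(\theta)+CR^3v^p\theta_0^2 .
\end{equation}
Now let $G\subset J$ be a union of at most $2R$ intervals of length at most $2h(v)$, and suppose that $\phi=\theta\1_{J\setminus G}+\lambda\1_G$ is admissible, with $|G|\lambda^2\le4v$. Cut $J$ with the fixed gap $h=h(v)$, and keep cutting the pieces that meet $G$ and are longer than $Rh$. In each generation at most $4R$ pieces meet $G$. So each generation costs at most $C(R^2h\theta_0^2+|G|\lambda^2)$. By Lemma \ref{L1}(i), the same bound holds for the total contribution of the short pieces meeting $G$. The $O(R^2)$ other pieces satisfy (\ref{up1}). Therefore
\begin{equation}\label{up2}
F(\theta\1_{J\setminus G}+\lambda\1_G)\le|J\setminus G|\Lambda(\theta)+CR^5v^p\theta_0^2+C|G|\lambda^2 .
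\end{equation}

\textit{Step 4. Lower bounds.} Put $\delta(J)=(|J|\Lambda(\theta)-F(\theta\1_J))_+$, and let $1+|J|\theta_0^2\le v$. If $|J|\le Rh(v)$, then $\delta(J)\le CRh(v)\theta_0^2$. Otherwise remove from $J$ a set $G$ of $R-1$ gaps of length $h(v)$, leaving $R$ intervals $J_k$ of length at most $|J|/R$. By convexity,
\[
F(\theta\1_J)\ge2F(\theta\1_{J\setminus G})-F(\theta\1_{J\setminus G}-\theta\1_G).
\]
Lemma \ref{L1}(iii) and (\ref{up2}) give $\delta(J)\le2\sum_k\delta(J_k)+CR^5v^p\theta_0^2$. Iterate with the values $1+vR^{-j}$ until (\ref{short}) applies. This yields $\delta(J)\le CR^6v^p\theta_0^2$.

Taking $J=I$ and $v=1+Du$, and using (\ref{up1}) and (\ref{room}), we obtain (\ref{press}). For (\ref{gaps}), bound the first term by (\ref{up2}). For the second, use (\ref{press}), (\ref{up2}) and
\[
F(\theta\1_{I\setminus G})\ge2F(\theta\1_I)-F(\theta\1_{I\setminus G}+2\theta\1_G).
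\]
Since $C|G|\le\ell$ by (\ref{room}), this gives (\ref{gaps}). $\diamond$

\begin{lma}\label{L2}
Let $I$, $N$ and $\theta$ be as in Proposition \ref{P1}, with $N\le L$. Let $\xi=(S(I)-N\theta)/\sqrt N$. After weighting $\PP$ by $\exp(\theta S(I)-\xi^2/(2B))$, the mean of $S(I)-N\theta$ is at most $\Psi/R^3$ in absolute value.
\end{lma}

\noindent\textbf{Proof.} Let $\E_\theta$ denote expectation after weighting by $e^{\theta S(I)}$, and let $\eta=\Psi/(R^5\sqrt N)$. Then $\Psi^{-12}\le\eta\le\sqrt u/R^5$. We must show that the weighted mean of $\xi$ is at most $R^2\eta$ in absolute value. For $|t|\le\sqrt u$, the cubic term of $\Lambda$ contributes $O(u|t|/\sqrt N)$ to $\log\E_\theta e^{t\xi}$. So (\ref{press}) and (\ref{room}) give
\begin{equation}\label{mgf}
|\log\E_\theta e^{t\xi}-t^2/2|\le\eta|t|+2\eta^2\qquad(|t|\le\sqrt u).
\end{equation}
Taking $t=\pm(1+\eta)$, we get $\E_\theta|\xi|\le5(1+\eta)$. Weighting by a decreasing function of $|\xi|$ lowers the mean of $|\xi|$. This settles the case $\eta\ge1/R$.

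Suppose $\eta<1/R$. Put $f(z)=\E_\theta e^{z\xi}-e^{z^2/2}$ and $T=\sqrt{\log(1/\eta)}$. For $|x|\le\log u$ and real $y$, (\ref{mgf}) gives
\[
|f(x)|\le C\eta(1+|x|)e^{x^2/2},\qquad|f(x+iy)|\le Ce^{x^2/2}.
\]
Hence $f(z)e^{-z^2+2iTz}$ is $O(\eta)$ on the boundary of the rectangle $|x|\le\log u$, $0\le y\le T$. By the maximum principle, $|f(iy)|\le C\eta e^{2T|y|}$ for $0\le y\le T$. The same bound holds for $y\ge T$, because $|f(iy)|\le2$, and for $y<0$ by symmetry. By Fourier inversion,
\[
|\E_\theta(\xi e^{-\xi^2/(2B)})|\le C\int|y|e^{-By^2/2}|f(iy)|\,dy\le C(1+T)\eta^{1-2/B}\le R\eta,
\]
by the choice of $B$. Finally $\E_\theta e^{-\xi^2/(2B)}$ is bounded below, because $\E_\theta|\xi|\le10$. $\diamond$

\medskip
We now couple tilted blocks. For laws $\mu$ and $\nu$ on $C[0,N]$, let $\pi_r(\mu,\nu)$ be the infimum, over all couplings, of the probability that the uniform distance exceeds $r$. For possibly random laws, we write $\mu\approx\nu$ if $\pi_{C\Psi}(\mu,\nu)$ is negligible for some $C$. Couplings are chosen measurably in the conditioning variables and are composed by gluing; see Villani (2009, Chapter 1 and Corollary 5.22).

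Let $\W$ be Wiener measure and $\mathfrak n_s$ the $N(0,s)$ density. Let $\beta_N$ be the law on $[0,N]$ of a Brownian bridge of length $(B+1)N$. It is obtained by weighting $\W$ by $\exp(-w(N)^2/(2BN))$.

A \emph{block of rank $i$} is an interval $I=\,]k,k+N]$ with $N=N_i$. If $i\ge1$, it consists of $R$ blocks of rank $i-1$, separated by gaps of length $g$ whose union is denoted by $G(I)$. Put $\omega_{I,\theta}(t)=S_{k+t}-S_k-\theta t$ for $t\in[0,N]$. Starting from the conditional probability given $\M_{k-g}$, define
\begin{itemize}
\item $\mu_{I,\theta}$, the law of $\omega_{I,\theta}$ after weighting by $\exp(\theta S(I\setminus G(I)))$;
\item $\nu_{I,\theta}$, the law of $\omega_{I,\theta}$ after weighting by $\exp(\theta S(I)-\omega_{I,\theta}(N)^2/(2BN))$.
\end{itemize}

\begin{prop}\label{P2}
Let $I\subset[1,3n]$ be a block of rank $i\le i_*$, and let $\theta^2N_i\le Du$. Then $\nu_{I,\theta}\approx\beta_{N_i}$. If $i\ge1$, then also $\mu_{I,\theta}\approx\W$.
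\end{prop}

\noindent\textbf{Proof.} In rank $0$, the path is surely $O(\Psi)$ and the bridge is almost certainly $O(\Psi)$, so any coupling will do. We proceed by induction on the rank.

\smallskip\textit{Step 1. From $\mu$ to $\nu$ in the same rank $i\ge1$.} Let $N=N_i$. We apply Lemma \ref{L4} of the Appendix to the weighted probability that defines $\mu_{I,\theta}$. We take $V_0=\theta S(G(I))$, $r=C\Psi\ge\Psi$, $\eta=r/\sqrt N$ and $v=A'u$, with $A'$ large. Note that $\eta^2\le Cu/R=o(u)$.

If $1\le t\le4\sqrt v/\eta$, then $t|\theta|\le4\sqrt{A'D}\,u/\Psi$, so (\ref{gaps}) applies with $\lambda=\pm t\theta$. By Lemma \ref{L1}(ii), almost certainly, the weighted conditional expectation of $e^{t|V_0|}$ is at most
\[
\exp(3+\Psi^2/N+\ell t^2\theta^2)\le\exp(C(1+t^2\eta^2))
\]
for all powers $t$ of $2$ in this range. By monotonicity, a bound of the same form holds for all $1\le t\le2\sqrt v/\eta$. Lemma \ref{L4} now gives $\nu_{I,\theta}\approx\beta_N$.

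\smallskip\textit{Step 2. Absorbing one block.} Let $I=\,]k,k+N]$ have a rank for which the statement on $\nu$ is known, and put $N'=(B+1)N$. Weight the conditional probability given $\M_{k-g}$ by $e^{\theta S(I)}$. Let $Y$ be the path $\omega_{I,\theta}$, continued after time $N$ by independent Brownian increments. We claim that $Y$ can be coupled with a Brownian motion $W$ so that, outside an event of negligible conditional probability,
\begin{equation}\label{absorb}
|Y-W|\le C\Psi\ \text{ on }[0,N'],\qquad|Y-W|\le\Psi/R\ \text{ on }[N',\infty[.
\end{equation}
By Lemma \ref{L1} and Chernoff's bound, we need only consider the values $y$ of $Y(N')$ with $y^2\le D'uN$, for a large $D'$. Put $\theta'=\theta+y/N'$. Completing the square, we see that, as functions of $S(I)$,
\begin{equation}\label{square}
e^{\theta S(I)}\mathfrak n_{BN}\bigl(y-\omega_{I,\theta}(N)\bigr)\ \propto\ \exp\Bigl(\theta'S(I)-\frac{\omega_{I,\theta'}(N)^2}{2BN}\Bigr).
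\end{equation}
So, given $Y(N')=y$, the path $Y(t)-ty/N'$ has law $\nu_{I,\theta'}$ on $[0,N]$. It then continues as a Brownian bridge that reaches $0$ at time $N'$. It can therefore be coupled within $C\Psi$ with a Brownian bridge $b$ of length $N'$, whose law does not depend on $y$. The probability of failure is negligible for each $y$. It remains so after integration in $y$, because the density of $Y(N')$ is at most $1$.

Next, let $f$ be the density that $Y(N')$ would have without the conditioning on $\M_{k-g}$. By Lemma \ref{L1}(ii), the conditional law of $Y(N')$ is at negligible total variation distance from $f$. Differentiating $f$, and using (\ref{square}) and Lemma \ref{L2}, we get
\[
\Bigl|\frac{f'(y)}{f(y)}+\frac y{N'}\Bigr|\le\frac{\Psi}{R^3BN}\qquad(y^2\le D'uN).
\]
Replace $f/\mathfrak n_{N'}$ outside this range by its values at the endpoints, and normalize. The resulting density lies between $N(-2\Psi/R^3,N')$ and $N(2\Psi/R^3,N')$ in the likelihood ratio order, hence in the stochastic order. It is proportional to $f$ on the range, and both densities give negligible mass to the complement. The quantile coupling thus provides an $N(0,N')$ variable $Y'$, independent of $b$, with $|Y'-Y(N')|\le\Psi/R$ outside a negligible event. Set $W(t)=b(t)+tY'/N'$ on $[0,N']$, and give $W$ the increments of $Y$ afterwards. This proves (\ref{absorb}).

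\smallskip\textit{Step 3. From $\nu$ in rank $i-1$ to $\mu$ in rank $i$.} Let $I=\,]k,k+N_i]$ have subblocks $I_1,\dots,I_R$ with right endpoints $k_1,\dots,k_R$, and put $k_0=k-g$. Let $Q$ be the weighted probability that defines $\mu_{I,\theta}$. Under $Q$, the conditional law of $(X_m)_{m\le k_j}$ given $\M_{k_{j-1}}$ is the original one weighted by
\[
e^{\theta S(I_j)}\,\E\bigl(e^{\theta S(I_{j+1}\cup\dots\cup I_R)}\,\big|\,\M_{k_j}\bigr).
\]
By Lemma \ref{L1}(ii), dropping the second factor causes a negligible error in total variation. So Step 2 applies to $I_j$ under $Q$. The errors stay negligible under $Q$, by the remark following Lemma \ref{L1}.

Start with a Brownian motion $W_R$ independent of everything else. For $j=R,\dots,1$, suppose that $W_j$ is a Brownian motion independent of $\M_{k_j}$. Apply Step 2 to the path $\omega_{I_j,\theta}$ continued by $W_j$. This gives a Brownian motion $W_{j-1}$ independent of $\M_{k_{j-1}}$. At any given time, at most $B+2$ of these steps cause an error $C\Psi$, and each of the others causes at most $\Psi/R$. Hence $W_0$ is within $C\Psi$ of the concatenation of the paths $\omega_{I_j,\theta}$, outside a negligible event.

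Finally we put the gaps back. Their cumulated contribution to $\omega_{I,\theta}$ is $O(\Psi)$, by the definition of $\mathcal E$ and (\ref{room}). In $W_0$ we insert independent Brownian pieces of total length at most $Rg$, whose contribution is almost certainly $O(\Psi)$. Thus $\mu_{I,\theta}\approx\W$. $\diamond$

\medskip
Beyond the scale $L$ we cannot afford to discard gaps, and the displacement caused by a block must decay with the distance. To this end we correct both the mean and the variance. Put
\begin{gather*}
r_k=\E(S_{k+2g}-S_k\,|\,\M_k),\qquad o_k=\Var(S_{k+2g}-S_k\,|\,\M_k)-2g,\\
d_{k,k'}=S_{k'}-S_k+r_{k'}-r_k,\qquad\Delta_{k,k'}=o_{k'}-o_k-(k'-k).
\end{gather*}
Surely $|r_k|\le C\Psi$ and $|o_k|\le C\Psi^2$. The next two propositions are stated for the window $]0,L]$. They hold, with the same proofs, for its translates contained in $]0,2n]$.

\begin{prop}\label{P3}
Let $m(z)=\E(\exp(zd_{0,L}+z^2\Delta_{0,L}/2)\,|\,\M_0)$. Almost certainly, for all $z=\theta+i\zeta$ with $\theta^2L\le Du$ and $\zeta$ real,
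\[
|m(z)-1|\le u^{-1}e^{3L\zeta^2}\qquad\text{and}\qquad|m'(z)|\le(CL|z|^2+\epsilon_n)e^{3L\zeta^2}.
\]
\end{prop}

\noindent\textbf{Proof.} Split $]0,L]$ into intervals $]k,k']$ with lengths between $h$ and $2h$, where $h=\lceil\Psi^7\rceil$. For one of them, write $d=d_{k,k'}$, $\Delta=\Delta_{k,k'}$ and $\E_k=\E(\cdot\,|\,\M_k)$. Then $|d|\le C\sqrt{hu}$ and $|\Delta|\le Ch$. We claim that
\begin{equation}\label{three}
\E_kd=0,\qquad\E_k(d^2+\Delta)=0,\qquad\E_k(d^3+3d\Delta)=\kappa(k'-k)+O(h/u),
\end{equation}
up to errors whose $\mathbb L^1$ norms are $O(L^4n^{-K/C_2})$. All the identities in the proof of this claim are understood in the same sense.

Write $S_{k'+2g}-S_k=G_1+G_2+U$, where $G_1$ and $G_2$ are the sums over the first two intervals of length $g$. By Lemma \ref{L1}(ii), the moments of $(G_2,U)$ given $\M_k$, and those of $U$ given $\M_{k+g}$, are the unconditional ones. Thus $\E_kd=\E_kU=0$. Also, by (\ref{cum}),
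\[
\Var(G_1+G_2+U\,|\,\M_k)=2g+o_k+\Var(G_2+U)-\Var\,G_2=2g+o_k+k'-k.
\]
Conditioning on $\M_{k'}$ shows that the left-hand side also equals $2g+\E_ko_{k'}+\E_kd^2$. This is the second identity.

For the third, put $\tilde d=G_1-r_k+G_2+U$. The variable $\tilde d-d$ is $O(\Psi)$ and is centered given $\M_{k'}$. Hence $\E_kd^3=\E_k\tilde d^3+O(\Psi^2\sqrt{hu})$. Next,
\[
\tilde d^3=(G_2+U)^3+3(G_1-r_k)U^2+O(\Psi^2\sqrt{hu}).
\]
The first term has conditional mean $\kappa(k'-k)+O(g)$. The second has conditional mean $3\E U^2\,\E_k(G_1-r_k)=0$. Finally $\E_k(d\Delta)=O(\Psi^2\sqrt{hu})$. Since $\Psi^2\sqrt{hu}\le h/u$, (\ref{three}) follows.

Put $\mathcal Z_k(z)=\exp(zd_{0,k}+z^2\Delta_{0,k}/2)$ and $m_k(z)=\E_0\mathcal Z_k(z)$. As $\Delta_{0,k}\ge-2L$,
\begin{equation}\label{mod}
|\mathcal Z_k(z)|\le\mathcal Z_k(\theta)e^{L\zeta^2}.
\end{equation}
Suppose $L|z|^2\le8Du$. Then $L|z|^3\le u^{-2}$, and $|\mathcal Z_k(z)|\le n^{D'\sqrt K}$ with $D'$ depending only on $D$. In the Taylor expansion of $\exp(zd+z^2\Delta/2)$ to the third order, the remainder is $O(|z|^4h^2u^2)=O(h|z|^3/u)$. So (\ref{three}) and (\ref{mod}) give, almost certainly and for all such $z$,
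\[
m_{k'}(z)=m_k(z)\Bigl(1+\frac{\kappa(k'-k)z^3}{6}\Bigr)+O\Bigl(\frac{h|z|^3}{u}\,m_k(\theta)e^{L\zeta^2}+\epsilon_n\Bigr).
\]
For real $z$, this recursion yields $m_k(\theta)\le2$. It then yields $|m_k(z)-1|\le CL|z|^3e^{L\zeta^2}+\epsilon_n$. Inserting this bound once more, we obtain
\[
m(z)=1+\kappa Lz^3/6+O\bigl((L|z|^3/u+\epsilon_n)e^{L\zeta^2}\bigr).
\]
For $L\zeta^2\le Du$, the proposition follows by Cauchy's estimate on a disc of radius $\min(|z|+\sqrt{\epsilon_n},L^{-1/2})$. For $L\zeta^2\ge Du$, we have $e^{L\zeta^2}\ge n$. It is then enough to use $|m(z)|\le2e^{L\zeta^2}$, which follows from (\ref{mod}), and Cauchy's estimate with radius $L^{-1/2}$. $\diamond$

\medskip
For $|o|\le C\Psi^2$, let $\W^o$ be the law of the centered Gaussian process with independent increments and variance $s+o\min(1,s/L)$. It is obtained from a Brownian motion by multiplying its increments on $[0,L]$ by $1+O(\Psi^2/L)$. Since $\Psi^2\sqrt{u/L}\to0$, we have the following fact, where $L'=(B+1)L$.

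\begin{itemize}
\item[(G)] The two processes are almost certainly within distance $1$ of each other. So are their bridges over $[0,T]$, for $L\le T\le L'$, between endpoints of size $O(\sqrt{uL})$.
\end{itemize}

\begin{prop}\label{P4}
Let $Z$ have conditional law $\W^{o_L}$ given $\M_L$. Define
\[
Y(s)=S_s+\frac sL(r_L-r_0)\quad(s\le L),\qquad Y(s)=d_{0,L}+Z(s-L)\quad(s\ge L).
\]
There is a process $Z'$, with conditional law $\W^{o_0}$ given $\M_0$, such that almost certainly $|Y-Z'|\le C\Psi$ on $[0,L']$ and, for all $s\ge L'$,
\begin{gather}
Y(s)^2\le Cs(u+\log s),\label{apriori}\\
|Y(s)-Z'(s)|\le\epsilon_n+CLs\int_s^\infty\frac{t+Y(t)^2}{t^4}\,dt.\label{far}
\end{gather}
\end{prop}

\noindent\textbf{Proof.} We work conditionally on $\M_0$, and write $d=d_{0,L}$. Bound (\ref{apriori}) follows from Lemma \ref{L1}(i) and standard Gaussian estimates, with a constant that does not depend on $K$.

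\smallskip\textit{Step 1. Times $s\ge L'$.} On this range $Y$ has Brownian increments, independent of $Y(L')$. Put $\rho=s+o_0$. The conditional Laplace transform of $Y(s)$ is $m(z)e^{\rho z^2/2}$. By Fourier inversion on the line $\Re z=y/\rho$, the density of $Y(s)$ is $q_s\mathfrak n_\rho$, where
\[
q_s(y)=\int m\bigl(y/\rho+ix/\sqrt\rho\bigr)\mathfrak n_1(x)\,dx .
\]
Since $\rho\ge BL$, Proposition \ref{P3} gives $|q_s-1|\le1/2$ and
\begin{equation}\label{score}
|(\log q_s)'(y)|\le CL\,\frac{s+y^2}{s^3}+\frac{\epsilon_n}{s}
\end{equation}
for all $y$ in the range allowed by (\ref{apriori}).

The law of $(Y(t))_{t\ge s}$ has density $q_s(Y(s))$ with respect to the corresponding restriction of $\W^{o_0}$. Under $\W^{o_0}$, the process $Y(s)/\rho$, indexed by the time $1/\rho$, is a Brownian motion, and $q_s(Y(s))$ is the density martingale. By Girsanov's theorem,
\[
Z'(s)=Y(s)-(s+o_0)\int_s^\infty(\log q_t)'(Y(t))\,\frac{dt}{t+o_0},\qquad s\ge L',
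\]
has the law of $\W^{o_0}$ restricted to $[L',\infty[$. Now (\ref{score}) gives (\ref{far}). In particular, $|Y(L')-Z'(L')|\le Cu$ almost certainly.

\smallskip\textit{Step 2. Times $s\le L'$.} Condition on $(Y(s))_{s\ge L'}$. For the earlier part of the path, this is the same as conditioning on $Y(L')=y$. We may assume $y^2\le DuL$, and we put $\theta=y/L'$ and $\omega(s)=Y(s)-\theta s$. The law of $(X_i)_{i\le L}$ is now weighted by
\[
\mathfrak n_{BL+o_L}(y-d)\ \propto\ \exp\Bigl(\theta d-\frac{\omega(L)^2}{2BL}+O(u\Psi^2/L)\Bigr).
\]
Let $I=\,]2g,L]$, which is a block of rank $i_*$, and let $G=\,]g,2g]\cup G(I)$. Let $Q$ be the conditional probability given $\M_0$, weighted by $\exp(\theta S_g+\theta S(I\setminus G(I)))$. The weighted law above is $Q$ weighted by $\exp(V_0-\omega(L)^2/(2BL))$, where
\[
V_0=\theta\bigl(S(G)+r_L\bigr)+O(u\Psi^2/L).
\]
We check the two hypotheses of Lemma \ref{L4}, with $r=C\Psi$, $\eta=r/\sqrt L$ and $v=A'u$.

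Under $Q$, the conditional law of $\omega_{I,\theta}$ given $\M_g$ is $\mu_{I,\theta}$. The path $\omega$ on $[0,L]$ differs by $O(\Psi)$ from the path that is zero on $[0,2g]$ and then follows $\omega_{I,\theta}$. So, by Proposition \ref{P2}, the law of $\omega$ under $Q$ is $\approx\W$.

For the exponential moments of $V_0$, note that $1/2\le e^{\theta S_g}\le2$ and that $u\Psi^2/L=O(\eta)$. By Jensen's inequality, replacing $r_L$ by $S_{L+2g}-S_L$ can only increase these moments. All the remaining indices exceed $g$. We therefore conclude as in Step 1 of Proposition \ref{P2}, applying (\ref{gaps}) to the interval $]g,L+2g]$ and the set $G\,\cup\,]L,L+2g]$.

By Lemma \ref{L4}, the conditional law of $\omega$ on $[0,L]$, given $\M_0$ and $Y(L')=y$, is $\approx\beta_L$. As before, the error can be integrated in $y$. On $[L,L']$, given $\M_L$ and $y$, the path $Y$ is a bridge of a process of law $\W^{o_L}$. By (G), the whole path $Y$ on $[0,L']$ can thus be coupled within $C\Psi$ with a Brownian bridge from $0$ to $y$. By (G) again and Step 1, it can be coupled within $C\Psi$ with a $\W^{o_0}$-bridge from $0$ to $Z'(L')$. This bridge defines $Z'$ on $[0,L']$. It has the correct conditional law given $\M_0$ and $(Z'(s))_{s\ge L'}$, so $Z'$ has conditional law $\W^{o_0}$. $\diamond$

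\subsection{Proof of Theorem \ref{T1}}\label{S32}

It is enough to treat large $n$. Let $t_j=jL$ for $0\le j\le j_*=\lceil n/L\rceil$. Start with a process $Z_{j_*}$ whose conditional law given $\M_{t_{j_*}}$ is $\W^{o_{t_{j_*}}}$. For $j=j_*,\dots,1$, apply Proposition \ref{P4} to the window $]t_{j-1},t_j]$ and the process $Z_j$. Denote by $Y_j$ the input path and by $Z_{j-1}$ the output. Put
\[
U_j(t)=S_{t_j}+r_{t_j}+Z_j(t-t_j),\qquad t\ge t_j .
\]
By (G), there is a standard Brownian motion $W$, independent of $\M_0$, such that almost certainly $|U_0-W|\le C\Psi$ on $[0,\infty[$. We now work on the almost certain event where this bound and the conclusions of Proposition \ref{P4} hold for all windows.

For $t\in[t_{j-1},t_j]$ we have $|S_t-U_{j-1}(t)|\le C\Psi$. For $t\ge t_j$, with $s_j=t-t_{j-1}$,
\[
U_j(t)-U_{j-1}(t)=Y_j(s_j)-Z_{j-1}(s_j).
\]
At most $B+2$ of the indices $j$ with $t_j\le t$ satisfy $s_j<L'$. Hence, by (\ref{far}), both $|U_j(t)-W(t)|$ for $t\ge t_j$ and $|S_t-W(t)|$ for $t\le n$ are at most $C\Psi+C\Sigma(t)$, where
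\[
\Sigma(t)=\sum_{j:\,s_j\ge L'}Ls_j\int_{s_j}^\infty\frac{s+Y_j(s)^2}{s^4}\,ds .
\]
By (\ref{apriori}), the $j$th term is at most $CL(u+\log s_j)/s_j$. There are at most $n$ terms, so $\Sigma(t)\le Cu^2$ for all $t$. This is not yet enough when $\gamma>1/2$, but it allows us to replace $Y_j$ by $W$. Indeed, for $s\ge L'$ we have $Y_j(s)=U_j(t_{j-1}+s)-U_{j-1}(t_{j-1})$, and $L$ is much larger than $(\Psi+u^2)^2$. Therefore
\[
Y_j(s)^2\le2\bigl(W(t_{j-1}+s)-W(t_{j-1})\bigr)^2+s .
\]
Fix an integer $t\le n$, and set
\[
\Omega_i=2^{-i/2}\sup\{|W(t')-W(t)|:\ t'\ge0,\ |t'-t|\le2^i\}.
\]
If $s_j\le s$ and $2^{i-1}<s\le2^i$, then $t_{j-1}$ and $t_{j-1}+s$ are both within $2^i$ of $t$. So $Y_j(s)^2\le s(1+16\Omega_i^2)$. Moreover, the sum of $Ls_j$ over $L'\le s_j\le s$ is at most $C\min(s,n)^2$. Exchanging the sum and the integral, we get
\[
\Sigma(t)\le C\sum_{i\ge0}\min(1,n^24^{-i})(1+\Omega_i^2)\le Cu+C\mathcal N(W)^2,
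\]
where $\mathcal N(W)^2=\sum_{i\ge0}\min(1,n^24^{-i})\Omega_i^2$.

The function $\mathcal N$ is a seminorm, and $\E\mathcal N(W)^2\le Cu$. For an absolutely continuous function $f$, Hardy's inequality gives
\[
\mathcal N(f)^2\le\sum_{i\ge0}2^{-i}\Bigl(\int_{|t'-t|\le2^i}|f'(t')|\,dt'\Bigr)^2\le C\int f'^2 .
\]
So $\mathcal N$ is Lipschitz for the Cameron--Martin norm, with an absolute constant. By Gaussian concentration, $\mathcal N(W)^2\le Cu$ almost certainly. After a union bound over $t\le n$, we obtain $\max_{t\le n}|S_t-W(t)|\le C\Psi$ almost certainly.

It remains to remove the conditioning. Use this construction on $\mathcal E$, and let $W$ be an independent Brownian motion on $\mathcal E^c$. Under the original probability, $W$ is a Brownian motion independent of $\M_0$, and the probability of failure increases by at most $n^{-K/(2C_0)}$. $\diamond$

\subsection{Proof of Corollary \ref{C1}}

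Let $n_k=2^{2^k}$. Apply Theorem \ref{T1}, with $n=n_k$ and $A=1$, to the sequence shifted by $n_{k-1}$. This gives a Brownian piece on $[n_{k-1},n_k]$, independent of $\M_{n_{k-1}}$. Generate it from its conditional law given $\M_{n_k}$, using fresh randomness for each $k$. It is then independent of the earlier pieces, so the concatenation is a Brownian motion. By the Borel--Cantelli lemma, the error on the $k$th piece is $O(2^{k/\gamma})$ almost surely. For $n_{k-1}<n\le n_k$, the accumulated error is $O(2^{k/\gamma})=O((\log n)^{1/\gamma})$. $\diamond$

\subsection{Proof of Theorem \ref{T2}}

Let $(T_j)_{j\in\mathbb Z}$ be iid nonnegative integers with $\PP(T_j\ge k)=\frac12\exp(-k^{\gamma_1})$ for $k\ge1$. Put $b=\gamma_1/\gamma_2$ and
\[
Y_i=\max\{T_j^b:\ j\le i<j+T_j\},\qquad X_i=Y_i-\E Y_i,
\]
where the maximum of the empty set is $0$. If $b=0$, $Y_i$ is a nondegenerate indicator. If $b>0$, then $\PP(Y_0>t)\le\sum_{k>t^{1/b}}k\,\PP(T_0=k)$, which gives (\ref{h2}).

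The sequence $(Y_i)_{i\ge k}$ coincides with the one built from $(T_j)_{j\ge1}$ alone, unless $j+T_j>k$ for some $j\le0$. Hence $\beta(k)\le2\sum_{m>k}\PP(T_0\ge m)$, and (\ref{H}) holds. Each $Y_i$ is nondecreasing in the $T_j$. By Harris' inequality the covariances are nonnegative, so $\sigma^2\ge\Var\,Y_0>0$.

Let $k_n=[(\frac12\log n)^{1/\gamma_1}]$, so that $\PP(T_0\ge k_n)\ge\frac12n^{-1/2}$. By the Borel--Cantelli lemma, almost surely for large $n$ there is a $j\in[1,n/2]$ with $T_j\ge k_n$. Then
\[
S_{j+k_n-1}-S_{j-1}\ge k_n(k_n^b-\E Y_0)\ge c''(\log n)^{1/\gamma}
\]
for some $c''>0$. On the other hand, the increments of any Brownian motion over subintervals of $[0,n]$ of length $k_n$ are almost surely $O(\sqrt{k_n\log n})$. This is $o((\log n)^{1/\gamma})$, because $1+1/\gamma_1<2/\gamma$. $\diamond$

\section{Appendix}

The first lemma turns a small change of a Gaussian measure into a small displacement. Write $H^r$ for the closed $r$-neighborhood of $H$ in the uniform norm, and $\Phi$ for the standard normal distribution function. We use two classical results. By Strassen (1965), $\pi_r(\nu,\mu)$ is the supremum of $\nu(H)-\mu(H^r)$ over closed sets $H$. By the isoperimetric inequality (Borell, 1975), if $\mu$ is a centered Gaussian law on $C[0,N]$ whose pointwise variances are at most $N$, then
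\[
\mu(H^{x\sqrt N})\ge\Phi\bigl(\Phi^{-1}(\mu(H))+x\bigr)\qquad(x\ge0).
\]

\begin{lma}\label{L3}
Let $w$ have such a law $\mu$, and let $V$ be a real random variable. Let $\eta>0$ and $v\ge1+4\eta^2$, and suppose that
\begin{equation}\label{hypV}
\log\E e^{t|V|}\le b(1+t^2\eta^2)\qquad\text{for }1\le t\le\sqrt v/\eta .
\end{equation}
Let $\nu$ be the law of $w$ after weighting by $e^V$. Then, for a constant $C$ depending only on $b$,
\[
\pi_{C\eta\sqrt N}(\nu,\mu)\le\exp\bigl(C(1+\eta^2)-v/2\bigr).
\]
\end{lma}

\noindent\textbf{Proof.} Let $\mu(H)=e^{-s^2}$, with $\log2\le s^2\le v$. Jensen's inequality, with $t=1\vee(s/\eta)$, gives
\[
\bigl|\log\E(e^V\,|\,w\in H)\bigr|\le\frac{b(1+t^2\eta^2)+s^2}{t}\le C\eta(s+\eta).
\]
In the same way $|\log\E e^V|\le C\eta(1+\eta)$. Hence
\begin{equation}\label{ratio}
|\log(\nu(H)/\mu(H))|\le C\eta(s+\eta).
\end{equation}
For $y\le0$ we have $(\log\Phi)'(y)\ge(1+|y|)/4$. So, if $\mu(H^{x\sqrt N})\le1/2$, isoperimetry gives
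\begin{equation}\label{iso}
\mu(H^{x\sqrt N})\ge\mu(H)\exp(c_0x(s+x)),
\end{equation}
with an absolute constant $c_0>0$. Take for $x$ a large multiple of $\eta$, so that the gain in (\ref{iso}) exceeds the loss in (\ref{ratio}), and put $r=x\sqrt N$. Let $H$ be closed.

Suppose first that $\mu(H^r)\le1/2$. If $\mu(H)\ge e^{-v}$, then $\nu(H)\le\mu(H^r)$. Otherwise, the Cauchy--Schwarz inequality gives $\nu(H)\le\exp(C(1+\eta^2)-v/2)$.

Suppose next that $\mu(H^r)>1/2$, and let $H_1$ be the complement of $H^{3r}$. Then $H_1^r$ is disjoint from $H^r$, so $\mu(H_1^r)\le1/2$. If $\mu(H_1)\ge e^{-v}$, then (\ref{ratio}) for $H_1^r$ and (\ref{iso}) for $H_1$ give $\nu(H_1^r)\ge\mu(H_1)$. Hence $\nu(H)\le\mu(H^{3r})$. Otherwise $\mu(H^{3r})\ge1-e^{-v}$. Strassen's theorem completes the proof. $\diamond$

\begin{lma}\label{L4}
Under a probability $Q$, let $\omega$ be a random element of $C[0,N]$ whose law $\mu$ satisfies $\pi_r(\mu,\W)\le\delta$. Put $\eta=r/\sqrt N$, and let $v\ge1+4\eta^2$. Let $V_0$ satisfy the inequality in (\ref{hypV}) for $1\le t\le2\sqrt v/\eta$. Let $\nu$ be the law of $\omega$ after weighting by $\exp(V_0-\omega(N)^2/(2BN))$. Then, for a constant $C$ depending only on $b$,
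\[
\pi_{Cr}(\nu,\beta_N)\le e^{C(1+\eta^2)}\bigl(\sqrt\delta+e^{-v/2}\bigr).
\]
\end{lma}

\noindent\textbf{Proof.} Enlarge the space to carry a Brownian motion $w$ such that $\Gamma=\{\|\omega-w\|_\infty\le r\}$ has probability at least $1-\delta$. Let $Q_1$ be $Q$ weighted by $\exp(-w(N)^2/(2BN))$. Then $Q_1\le2Q$, and $w$ has law $\beta_N$ under $Q_1$. Put
\[
V=V_0-\1_\Gamma\,\frac{\omega(N)^2-w(N)^2}{2BN},\qquad\text{so that}\quad|V|\le|V_0|+\eta\,\frac{|w(N)|}{\sqrt N}+\eta^2 .
\]
By the Cauchy--Schwarz inequality, $V$ satisfies (\ref{hypV}) under $Q_1$, with another constant. So Lemma \ref{L3} applies to $w$ and $V$ under $Q_1$.

The measures $\exp(V-w(N)^2/(2BN))Q$ and $\exp(V_0-\omega(N)^2/(2BN))Q$ coincide on $\Gamma$. On $\Gamma^c$ both are dominated by $e^{V_0}Q$, so their mass there is at most $e^{C(1+\eta^2)}\sqrt\delta$. The first has total mass at least $e^{-C(1+\eta^2)}$. After normalization, their total variation distance and the probability of $\Gamma^c$ are thus at most $e^{C(1+\eta^2)}\sqrt\delta$. Since $\|\omega-w\|_\infty\le r$ on $\Gamma$, the lemma follows. $\diamond$

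\section*{References}
{\small\setlength{\parindent}{0pt}

B\'artfai, P. (1966). Die Bestimmung der zu einem wiederkehrenden Prozess geh\"orenden Verteilungsfunktion aus den mit Fehlern behafteten Daten einer einzigen Realisation. \emph{Studia Sci. Math. Hungar.} 1.

Berkes, I., Liu, W. and Wu, W. B. (2014). Koml\'os--Major--Tusn\'ady approximation under dependence. \emph{Ann. Probab.} 42, 794--817.

Borell, C. (1975). The Brunn--Minkowski inequality in Gauss space. \emph{Invent. Math.} 30.

Cuny, C., Dedecker, J., Korepanov, A. and Merlev\`ede, F. (2020). Rates in almost sure invariance principle for quickly mixing dynamical systems. \emph{Stoch. Dyn.} 20. arXiv:1811.09094.

Cuny, C., Dedecker, J. and Merlev\`ede, F. (2023). Strong approximations for a class of dependent random variables with semi exponential tails. arXiv:2305.13001.

Dedecker, J., Merlev\`ede, F. and Rio, E. (2023). Deviation inequalities for dependent sequences with applications to strong approximations. arXiv:2307.02255.

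Dedecker, J. and Prieur, C. (2004). Coupling for $\tau$-dependent sequences and applications. \emph{J. Theoret. Probab.} 17.

Eldan, R., Mikulincer, D. and Zhai, A. (2020). The CLT in high dimensions: quantitative bounds via martingale embedding. \emph{Ann. Probab.} 48.

F\"ollmer, H. (1985). An entropy approach to the time reversal of diffusion processes. In \emph{Stochastic Differential Systems}, Springer.

Gordin, M. I. (1969). The central limit theorem for stationary processes. \emph{Dokl. Akad. Nauk SSSR} 188.

Hochbaum, D. S. and Maass, W. (1985). Approximation schemes for covering and packing problems in image processing and VLSI. \emph{J. ACM} 32.

Koml\'os, J., Major, P. and Tusn\'ady, G. (1975, 1976). An approximation of partial sums of independent RV's and the sample DF, I and II. \emph{Z. Wahrsch. Verw. Gebiete} 32, 111--131, and 34, 33--58.

Merlev\`ede, F., Peligrad, M. and Rio, E. (2011). A Bernstein type inequality and moderate deviations for weakly dependent sequences. \emph{Probab. Theory Related Fields} 151. Numbering as in arXiv:0902.0582.

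Merlev\`ede, F. and Rio, E. (2012). Strong approximation of partial sums under dependence conditions with application to dynamical systems. \emph{Stochastic Process. Appl.} 122.

Merlev\`ede, F. and Rio, E. (2015). Strong approximation for additive functionals of geometrically ergodic Markov chains. \emph{Electron. J. Probab.} 20.

Philipp, W. and Stout, W. (1975). Almost sure invariance principles for partial sums of weakly dependent random variables. \emph{Mem. Amer. Math. Soc.} 161.

Strassen, V. (1965). The existence of probability measures with given marginals. \emph{Ann. Math. Statist.} 36.

Villani, C. (2009). \emph{Optimal Transport: Old and New}. Springer.
}

\end{document}
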